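# A fast predator destroys coexistence in the spatial rock–paper–scissors model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Three species occupy the sites of $\mathbb Z^d$, and each invades the previous one in cyclic order. Durrett asked for a proof that they coexist for all invasion rates. We show that this is false in every dimension and for every symmetric finite-range interaction, including the nearest-neighbor one on $\mathbb Z^2$. If one species is faster than its prey and its own predator is fast enough, then every stationary distribution is concentrated on the three constant configurations.

The threshold depends on the interaction: for any given rates, dispersal on two well-separated scales restores coexistence. Both proofs follow the fate of large flocks, through comparisons with growth processes and with oriented percolation.

*AMS subject classifications.* Primary 60K35; secondary 92D25.

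*Keywords.* Interacting particle systems, cyclic competition, coexistence, phase transition, comparison with percolation.

## 1. Introduction

In cyclic competition, each of three species displaces one of the others and is displaced by the third. Strains of *E. coli* provide a well-known example [15]. In the simplest well-mixed model the densities move along neutral cycles, and random fluctuations eventually remove two species. Simulations on a lattice show instead a persistent mosaic of all three [11, 14, 20]. This is a standard argument for the claim that space protects diversity.

The usual spatial model is the cyclic biased voter model studied by Durrett and Levin [11]. Each site of $\mathbb Z^d$ holds one individual of type $1$, $2$ or $3$. With types read modulo $3$, the transitions are

$$i-1\to i\qquad\text{at rate }\beta_i f_i,$$

where $f_i$ is the fraction of neighbors of type $i$. Durrett [9, Problem 7] asked for a proof that coexistence always occurs in this model, the basic case being $\mathbb Z^2$. As a partial step, he asked for coexistence for some parameters.

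With equal rates the process is the three-color cyclic particle system of Bramson and Griffeath [4]. Its behavior on the line is known.

**Theorem 1.1** ([13, Theorem 1]). *Consider the nearest-neighbor process $(\eta_t)$ on $\mathbb Z$ with equal rates, started from the uniform product measure. Then $\mathbb P(\eta_t(x)=\eta_t(y))\to1$ for all $x,y$.*

The proof uses the fact that interfaces on the line are never created. This fails in higher dimension and for longer ranges. In the other direction, general coexistence theorems such as those of [8] need a mean-field equation with a repelling boundary, which the cyclic model does not have. We know of no published result that decides the problem for any choice of rates when $d\ge2$.

Our results have a parallel in Borrello's work on metapopulations [2]. There, a species dies out if its small colonies are removed quickly (a strong Allee effect) and new colonies are founded by single individuals. It survives if it can move in flocks large enough to sustain themselves. Both statements are proved by estimates in space–time boxes and a comparison with percolation. Similar effects appear in cyclic competition.

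Section 2 defines the process and states the tools.

In Section 3 we study *Model I*, in which the interaction is arbitrary and type $3$ is fast. This predator has the effect on type $2$ that the Allee effect has in [2]. Theorem 3.1, our main result, shows that *there is no coexistence when $\beta_1<\beta_2$ and $\beta_3$ is large*. Durrett's problem therefore has a negative answer.

In Section 4 we study *Model II*, in which the rates are arbitrary and a small fraction of the offspring travels far. Flocks containing all three types then sustain themselves, and there is coexistence (Theorem 4.1). Together, the two theorems give a fixed interaction for which both behaviors occur.

The proofs are in Section 5.

## 2. Background and tools

A *kernel* is a symmetric probability distribution $p$ on $\mathbb Z^d$ whose support is finite and generates $\mathbb Z^d$. We write $x\sim y$ if $x\ne y$ and $p(y-x)>0$, and we let $p_*$ be the smallest positive value of $p$. Given $\beta_1,\beta_2,\beta_3>0$, the process $(\eta_t)_{t\ge0}$ on $\{1,2,3\}^{\mathbb Z^d}$ makes at $x$ the transitions

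$$i-1\to i\quad\text{at rate }\beta_if_i(x,\eta),\qquad f_i(x,\eta)=\sum_y p(y-x)\mathbf 1_{\{\eta(y)=i\}}.\tag{2.1}$$

It is a Feller process [17]. The three constant configurations are absorbing.

**Definition 2.1.** There is *coexistence* if there is a stationary distribution under which each type almost surely occupies infinitely many sites.

We use the graphical representation. For $y\sim x$, draw *$i$-arrows* from $y$ to $x$ at rate $\beta_ip(y-x)$. Such an arrow gives type $i$ to $x$ if $y$ has type $i$ and $x$ has type $i-1$.

An *$i$-path* moves forward in time and may jump only along $i$-arrows. A site of type $i$ is joined to any earlier time by an $i$-path along which the type is $i$. A *lineage* is a right-continuous $2$-path $\gamma$ such that $\eta_t(\gamma(t))=2$ at all times at which it is defined.

The cyclic process is not attractive, so there is no worst boundary condition of the kind used in [2]. We work instead with bounds that are uniform in the initial configuration. The comparison process is the set of sites reached by $i$-paths. This is Richardson's growth model [19], which is attractive.

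**Lemma 2.2.** *Let $\beta_2=1$, and let $\tau(y)$ be the first time at which a $2$-path from $(0,0)$ reaches $y$. There is a norm $\|\cdot\|$ on $\mathbb R^d$ such that, for each $\delta>0$, there are $c,C>0$ with*

$$\mathbb P\big(|\tau(y)-\|y\||>\delta\|y\|+u\big)\le Ce^{-c(\|y\|+u)},\qquad y\in\mathbb Z^d,\ u\ge0 .$$

Estimates of this kind are classical. We include a short proof for general kernels.

For Model II we need two more results. The first concerns oriented site percolation on $\{(z,n):z+n\text{ even},\ n\ge0\}$, with edges from $(z,n)$ to $(z\pm1,n+1)$.

**Theorem 2.3** ([7, Theorem 4.2]). *For each $M$ there is $\theta_M>0$ with the following property. Suppose that, for every $k$, any $k$ sites at mutual $\ell^\infty$-distance greater than $M$ are all closed with probability at most $\theta_M^k$. Choose sources at level $0$ by an independent Bernoulli field of any positive density. Then*

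$$\liminf_{n\to\infty}\mathbb P\big(\text{an open path joins a source to }(0,2n)\big)\ge19/20 .$$

**Theorem 2.4** (Meyer; see [5]). *Let $A_j$ be counting processes with no common jumps and with continuous unbounded compensators $\widetilde A_j$. Then $A_j(t)=\Pi_j(\widetilde A_j(t))$, where the $\Pi_j$ are independent Poisson processes of rate one, independent of the initial $\sigma$-field.*

## 3. Model I: A fast predator

Fix any kernel. Assume that type $2$ is faster than its prey, type $1$, and let its predator, type $3$, be very fast. Write $N_t(x)$ for the number of changes of type at $x$ up to time $t$.

**Theorem 3.1.** *Let $d\ge1$, let $p$ be a kernel, and let $0<\beta_1<\beta_2$ and $\alpha\in(0,1)$. There is $K<\infty$ such that, for each $\beta_3\ge K$, there is $C<\infty$ with*

$$\mathbb E_\eta N_t(x)\le Ct^{\alpha}$$

*for every initial configuration $\eta$, every site $x$ and every $t\ge1$.*

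**Corollary 3.2.** *For these rates, and for all sites $x,y$,*

$$\sup_\eta\frac1t\int_0^t\mathbb P_\eta\big(\eta_s(x)\ne\eta_s(y)\big)\,ds=O(t^{\alpha-1}).$$

*Every stationary distribution, translation invariant or not, is concentrated on the three constant configurations. In particular, there is no coexistence.*

When $\beta_1=0$ the process is chase-escape [10], and a fast predator simply follows the trail of type $2$. When $\beta_1>0$, type $1$ can cut that trail. A large colony of type $2$ is then expected to leave many fragments along its boundary as it is eaten, and a fragment cannot die until it meets a predator again.

The hypothesis $\beta_1<\beta_2$ deals with these fragments. A colony that has been eaten leaves behind a large region of type $3$. Type $1$ erodes this region, but a fragment grows toward it faster than it recedes. The fragment therefore meets the predator while it is still small.

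The proof has three parts.

1. An individual of type $2$ that lives for a long time is the center of a large flock (Proposition 5.5).
2. The founder of a long lineage is itself of type $2$ for a long time (Proposition 5.7).
3. Only boundedly many large flocks fit near a given site at each scale, so the times at which that site changes form a sparse set.

The first two parts use induction on scales, in which a failure at one scale requires two failures at the scale below. This device is standard; see, for example, [3].

## 4. Model II: Dispersal on two scales

We now ask whether the threshold $K$ can be chosen independently of the kernel. Let $u_r$ be the uniform distribution on $[-r,r]^d\cap\mathbb Z^d$, and take

$$p=(1-g)\,u_{2\ell}+g\,u_{2L}.\tag{4.1}$$

Most offspring stay within a distance of order $\ell$, and a fraction $g$ travels a distance of order $L$.

**Theorem 4.1.** *Let $d\ge1$, $\beta_1,\beta_2,\beta_3>0$ and*

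$$0<g\le \frac{5^{-d}\min_i\beta_i}{16\max_i\beta_i}.$$

*If $\ell$ is large enough and $L$ is a large enough multiple of $\ell$, there is coexistence for the kernel (4.1). The stationary distribution can be taken translation invariant.*

Theorems 3.1 and 4.1 immediately give a phase transition.

**Corollary 4.2.** *For any $d\ge1$, $0<\beta_1<\beta_2$ and $\beta_3>0$, there is a kernel for which the three types coexist at these rates, and do not coexist once $\beta_3$ is replaced by a sufficiently large value.*

The mechanism is the following. If one type is rare at scale $L$, then the composition of the long-distance immigrants changes slowly. A flock of size $\ell$ containing all three types receives a steady supply of one of them. This breaks the neutrality of its cycles, so the flock persists and spreads.

The stabilizing effect of spontaneous changes of type is known in mean-field models [18]. Two dispersal scales have been used to obtain coexistence in other systems [6, 16]. The idea of using the scarcity of a type to control the environment in which it recovers comes from [12].

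**Remark 4.3.** The kernel (4.1) gives unequal weights to the neighbors. We do not prove coexistence for any rates with the nearest-neighbor kernel. In particular, the case of equal rates on $\mathbb Z^2$ remains open.

## 5. Proofs

### 5.1. Proof of Lemma 2.2

The function $m(y)=\mathbb E\tau(y)$ is finite, symmetric and subadditive. Hence $m(y)=\|y\|+o(|y|)$ for a seminorm $\|\cdot\|$. The expected number of $2$-paths from $(0,0)$ with $k$ jumps by time $t$ is at most $t^k/k!$. Thus $m(y)\ge c|y|$ for large $|y|$, and $\|\cdot\|$ is a norm.

For concentration we use the martingale of Aldous [1]. Let $A_t$ be the set reached by time $t$, and let $h(A)$ be the mean time needed to reach $y$ from $A$. Then $h(A_t)+t\wedge\tau$ is a martingale, where $\tau=\tau(y)$.

Its jumps lie in $[-1/p_*,0]$, because any given neighbor of $A$ is added in mean time at most $1/p_*$. Before $\tau$, the jump sizes weighted by their rates sum to $-1$. The predictable quadratic variation is therefore at most $(t\wedge\tau)/p_*$.

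Since $e^x-1-x\le x^2$ for $|x|\le1$, the exponential supermartingale and Fatou's lemma give

$$\mathbb E\exp\big(\theta(\tau-m(y))-\theta^2\tau/p_*\big)\le1,\qquad|\theta|\le p_* .$$

Markov's inequality, with small $\theta$ of either sign, proves the lemma. $\square$

### 5.2. Model I

Rescale time so that $\beta_2=1$ and $\beta_1<1$. Fix numbers $\beta_1<b<a<1<v$ and $\kappa>0$ such that

$$\frac va\le\frac32,\qquad\kappa\le\frac1{100},\qquad(1-7\kappa)\Big(1+\frac ab\Big)>1+\frac va,\qquad 2\cdot201^d\,(20\kappa)^{\alpha/2}\le1.\tag{5.1}$$

To do so, choose $b$ first, then $a$ and $v$ close to $1$, and then $\kappa$ small. Until Section 5.2.4, constants may depend on these numbers, on $\beta_1$ and on $p$, but not on $\beta_3$ or on the initial configuration.

Let $B(x,r)$ be the set of sites at distance less than $r$ from $x$ in the norm of Lemma 2.2. The radius of the flock around $x$ is

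$$\rho_t(x)=\inf\{\|y-x\|:\eta_t(y)\ne2\}.$$

We say that *$x$ is $2$ on $I$* if $\eta_t(x)=2$ for all $t\in I$.

#### 5.2.1. Speed estimates

For each pair of sites $x,y$, fix a *straight path* $x=z_0\sim\dots\sim z_m=y$ with

$$m\le C_0\|y-x\|,\qquad\|z_j-x-(j/m)(y-x)\|\le C_0 .$$

Such a path is obtained by writing $y-x$ as a sum of steps and interleaving the different kinds of steps evenly. Note that $j\le C_0(\|z_j-x\|+C_0)$.

Let $\mathcal S(n,\Delta)$ be the event that the following hold for all $\|x\|,\|y\|\le n$ and $0\le s\le t\le n$.

* **(S1)** Every $1$-path on $[s,t]$ that starts or ends at $x$ has displacement at most $b(t-s)+\Delta$.
* **(S2)** Every $2$-path on $[s,t]$ that starts or ends at $x$ has displacement at most $v(t-s)+\Delta$.
* **(S3)** The $3$-path from $(x,s)$ that follows the straight path to $y$, always using the first available arrow, makes its $j$th jump by time $s+\kappa\|z_j-x\|+\Delta$, for every $j$.

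There is $K_0$ such that, for $\beta_3\ge K_0$ and $n\ge1$,

$$\mathbb P(\mathcal S(n,\Delta)^c)\le Cn^Ce^{-c\Delta}.\tag{5.2}$$

Indeed, it suffices to consider integer times, at the cost of a constant in $\Delta$. Then (S1) and (S2) follow from Lemma 2.2, a change of time scale and time reversal. For (S3), the time taken by $j$ jumps is a sum of $j$ independent exponential variables of rates at least $\beta_3p_*$, and Chernoff's bound applies.

Below, $C_1$ is a sufficiently large constant depending only on the kernel. The first lemma says that, while its center survives, a flock shrinks no faster than type $1$ advances.

**Lemma 5.1.** *Assume $\mathcal S(n,\Delta)$ with $\Delta\ge C_1$. Suppose that $x$ is $2$ on $[s,u]\subset[0,n]$, that $\rho_s(x)\ge r\ge 0$, and that $\|x\|+r\le n$. Then*

$$\rho_t(x)\ge r-b(t-s)-3\Delta\qquad\text{for }s\le t\le u-\kappa r-\Delta .$$

*Proof.* By (S1), a site $z$ is not of type $1$ at a time $t'\in[s,n]$ if

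$$\|z-x\|+b(t'-s)<r-\Delta.\tag{5.3}$$

Let $\|y-x\|+b(t-s)<r-3\Delta$. Then $\eta_t(y)\ne1$. Suppose that $\eta_t(y)=3$, and follow the path of (S3) from $(y,t)$ to $x$.

Its jump from $z_j$ to $z_{j+1}$ occurs at a time $t'\le t+\kappa\|z_{j+1}-y\|+\Delta\le u$. Since the path is straight, both sites $z\in\{z_j,z_{j+1}\}$ satisfy

$$\|z-x\|+\|z_{j+1}-y\|\le\|y-x\|+C_1 .$$

They therefore satisfy (5.3), and neither is of type $1$ during $[s,t']$. By induction on $j$, type $3$ is carried along the whole path. It reaches $x$ by time $u$, a contradiction. $\square$

For $L>0$ and $a'\in(0,1)$, define the event that a flock fails to grow:

$$F(x,s;L,a')=\big\{x\text{ is }2\text{ on }[s,s+2L],\ \ \rho_{s+L}(x)<\min(\rho_s(x),3L)+a'L\big\}.$$

**Lemma 5.2.** *In the setting of Lemma 5.1, let $\Delta\le L/4$ and $u\ge s+3L+\kappa r$. Then $\rho_{s+L}(x)\ge r-2L$. If none of the events $F(z,s;L,a')$ with $\|z\|\le n$ occurs, then*

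$$\rho_{s+L}(x)\ge r+a'L-C_1 .$$

*Proof.* The first claim follows from Lemma 5.1. The second is immediate if $r\le3L$.

Let $r>3L$. By Lemma 5.1, each site $z$ with $\|z-x\|\le r-3L$ is $2$ on $[s,s+2L]$. It also has $\rho_s(z)\ge3L$, so $\rho_{s+L}(z)\ge3L+a'L$. The balls $B(z,3L+a'L)$ cover $B(x,r+a'L-C_1)$. $\square$

The next lemma starts both inductions. Fix a finite set $\Lambda\ni0$ and a time $T$. A *slow arrow* is a $1$-arrow or a $2$-arrow pointing into $\Lambda$ during $[0,T]$. A *cluster* is a connected component of the sites of type $2$ in $\Lambda$.

**Lemma 5.3.** *With probability at least $1-C(\Lambda,T)/\beta_3$, the following holds. Let $\sigma$ be the time of a slow arrow, and suppose that a lineage from $(0,0)$ stays in $\Lambda$ up to time $\sigma$. Then, up to time $\sigma$, the cluster of the origin loses no site, and it contains every $2$-path in $\Lambda$ that starts from it.*

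*Proof.* The expected number of transitions $2\to3$ in $\Lambda$ by time $T$ is at most $|\Lambda|(1+T)$. While $\Lambda$ contains two neighbors of types $2$ and $3$, these transitions occur at rate at least $\beta_3p_*$. So the expected time during which there is such a pair is at most $|\Lambda|(1+T)/(\beta_3p_*)$.

Slow arrows have total rate at most $2|\Lambda|$. Hence, with the stated probability, there is no such pair just before any slow arrow. Assume this.

Between slow arrows, the only transitions in $\Lambda$ are $2\to3$. When the next slow arrow arrives, each cluster is therefore either intact or entirely eaten. Slow arrows themselves remove no site of type $2$.

By induction over the slow arrows, the lineage stays in the cluster of the origin, and this cluster is intact. The target in $\Lambda$ of a $2$-arrow from the cluster is not of type $3$, so it belongs to the cluster after the arrow. $\square$

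For a large integer $L_0$, put

$$L_{k+1}=L_k\lfloor\sqrt{L_k}\rfloor,\qquad\psi(L)=\exp\big(-(\log L)^{3/2}\big).\tag{5.4}$$

**Lemma 5.4.** *Suppose that nonnegative numbers $q_k$ satisfy*

$$q_{k+1}\le CL_{k+1}^C\big(q_k^2+e^{-c\sqrt{L_k}}+\psi(L_k)^2\big).$$

*If $L_0$ is large enough in terms of $c$ and $C$, and $q_0\le\psi(L_0)$, then $q_k\le\psi(L_k)$ for all $k$. The same holds with $\psi(L)$ replaced throughout by $L^{-A}$, for any fixed $A>3C$ and $L_0$ large enough in terms of $c$, $C$ and $A$.*

*Proof.* Use induction and $L_{k+1}\le L_k^{3/2}$. In the first case the induction closes because $(3/2)^{3/2}<2$. In the second it closes because $3C/2-2A<-3A/2$. $\square$

#### 5.2.2. A long life produces a large flock

Let $\mathcal C(n,\Delta)$ be the following event: for all $\|x\|,\|y\|\le n$ and $0\le s<u\le n$,

$$x\text{ is }2\text{ on }[s,u)\ \Longrightarrow\ y\text{ is }2\text{ on }\Big[s+\frac{\|x-y\|}a+\Delta,\ u-\kappa\|x-y\|-\Delta\Big].\tag{5.5}$$

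**Proposition 5.5.** *There is $K_1$ such that, for all $\epsilon\in(0,1)$ and $j>0$,*

$$\mathbb P_\eta\big(\mathcal C(n,n^\epsilon)^c\big)=O(n^{-j}),$$

*uniformly in $\eta$ and in $\beta_3\ge K_1$.*

*Proof.* Set $a_0=(1+a)/2$ and

$$a_{k+1}=a_k-C_1/L_k-6L_k/L_{k+1}.$$

If $L_0$ is large, then $a_k\ge a$ for all $k$. Let $q_k=\sup_\eta\mathbb P_\eta(F(0,0;L_k,a_k))$.

(i) *The recursion.* Write $L=L_k$, $L'=L_{k+1}$, $n=10L'$ and $\Delta=\sqrt L$. Call an integer $i\in[0,L'/L)$ *bad* if $F(z,iL;L,a_k)$ occurs for some $\|z\|\le n$.

If there are three bad integers, two of them differ by at least $2$. By the Markov property, this has probability at most $Cn^Cq_k^2$.

Suppose that there are at most two, that $\mathcal S(n,\Delta)$ holds, and that the origin is $2$ on $[0,2L']$. Starting from $r=\min(\rho_0(0),3L')$, apply Lemma 5.2 at the times $iL$. The lower bound on the radius gains $a_kL-C_1$ when $i$ is not bad, and loses at most $2L$ when it is. This bound never exceeds $4L'$, so the hypotheses of the lemma remain valid. Thus

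$$\rho_{L'}(0)\ge r+\frac{L'}L(a_kL-C_1)-6L=r+a_{k+1}L' .$$

With (5.2), this gives the recursion of Lemma 5.4.

(ii) *The first scale.* Let $L=L_0$, $\Lambda=B(0,10L)$ and $T=2L$. By Lemma 2.2 and (5.2), outside an event of probability $CL^Ce^{-c\sqrt L}$ both of the following hold.

* There is a slow arrow during $[L,2L]$.
* Whenever $\|z\|\le3L$ and $\|y-z\|\le a_0L+C_1$, a $2$-path in $\Lambda$ joins $(z,0)$ to $(y,L)$.

Assume also that the conclusion of Lemma 5.3 holds and that the origin is $2$ on $[0,2L]$. Put $r=\min(\rho_0(0),3L)$. Straight paths show that $B(0,r-C_0)$ lies in the initial cluster of the origin. So each site of $B(0,r+a_0L)$ is within distance $a_0L+C_1$ of a site of that cluster in $B(0,3L)$.

Lemma 5.3, applied to the lineage that stays at the origin, now gives $\rho_L(0)\ge r+a_0L$. Therefore

$$q_0\le CL_0^Ce^{-c\sqrt{L_0}}+C(L_0)/\beta_3 .$$

Choose $L_0$ large and then $K_1\ge K_0$ large. Lemma 5.4 gives $q_k\le\psi(L_k)$ for all $k$.

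(iii) *Conclusion.* For large $n$, choose $k$ with $n^{\epsilon/2}\le L=L_k\le n^{3\epsilon/4}$. Outside an event of probability $O(n^{-j})$, the event $\mathcal S(10n,\sqrt L)$ holds and no event $F(z,iL;L,a_k)$ occurs with $\|z\|\le10n$ and $iL\le n$.

Let $x$ be $2$ on $[s,u)$, put $D=\|x-y\|$, and let $t$ lie in the interval on the right of (5.5), with $\Delta=n^\epsilon$. Let $t'$ be the last multiple of $L$ not exceeding $t$.

Apply Lemma 5.2 at the successive multiples of $L$ in $[s,t')$, capping the radius at $D+3L$. Since $a_kL-C_1\ge aL$ and $L=o(n^\epsilon)$, we get

$$\rho_{t'}(x)\ge\min\big(D+3L,\ a(t-s-2L)\big)=D+3L .$$

Lemma 5.1 then gives $\rho_t(x)>D$. The time conditions in both lemmas hold because $t\le u-\kappa D-n^\epsilon$. $\square$

#### 5.2.3. A long lineage has a long-lived founder

Let $G(x,s;L)$ be the event that some lineage from $(x,s)$ lasts until time $s+L$, while $x$ fails to be $2$ on $[s+L/100,s+L/4]$.

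Given $L$ and $n$, a *grid time* is a multiple of $\ell=L/20$ in $[0,n-L]$. A grid time $t$ is *clean* if none of the events $G(z,t;L)$ with $\|z\|\le n$ occurs.

**Lemma 5.6.** *Assume $\mathcal S(n,\Delta)$ and $\mathcal C(n,\Delta)$, with $\Delta\le\kappa\ell$. Let $s\le s'$ be grid times such that all grid times in $[s,s']$ are clean. Let $\gamma$ be a lineage in $B(0,n)$ defined on $[s,s'+L]$. For a grid time $t\in[s,s']$, set*

$$U(t)=n\wedge\inf\{u\ge t+L/100:\eta_u(\gamma(t))\ne2\}.$$

*Then $U(t)\ge t+L/4$ and $|U(s)-U(s')|\le3\kappa(s'-s)$.*

*Proof.* The first claim holds because $t$ is clean.

By (S2), the distance $D$ between $\gamma(t)$ and $\gamma(t+\ell)$ is at most $v\ell+\Delta$. Hence $D/a+\Delta\le2\ell$ and $\kappa D+\Delta\le3\kappa\ell$. By (5.5), each of these two sites is $2$ from time $t+3\ell+L/100$ until $3\kappa\ell$ before the value of $U$ for the other.

Since $t+3\ell+L/100<t+L/4$, it follows that $|U(t)-U(t+\ell)|\le3\kappa\ell$. Sum over $t$. $\square$

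**Proposition 5.7.** *For every $A>0$ there are $K_2$ and a sequence $(L_k)$ as in (5.4) such that, for $\beta_3\ge K_2$,*

$$q_k:=\sup_\eta\mathbb P_\eta\big(G(0,0;L_k)\big)\le L_k^{-A}\qquad\text{for all }k .$$

*Proof.* We take $\beta_3\ge K_1$ and choose a new $L_0$. Write $L=L_k$, $L'=L_{k+1}$, $n=10L'$ and $\Delta=\sqrt L\ge n^{1/4}$.

Suppose that $\mathcal S(n,\Delta)$ and $\mathcal C(n,\Delta)$ hold. Suppose also that, for some grid time $w$, all grid times outside $[w,w+L)$ are clean. Let $\gamma$ be a lineage from $(0,0)$ that lasts until time $L'$. By (S2) it stays in $B(0,2L')$. We claim that

$$\text{the origin is }2\text{ on }[L'/100,\,L'/4].\tag{5.6}$$

If $w\ge0.3L'$, apply Lemma 5.6 with $s=0$ and with $s'$ the last grid time before $0.29L'$. It gives $U(0)\ge(1-3\kappa)s'>L'/4$, which proves (5.6).

Now let $w<0.3L'$. Apply Lemma 5.6 with $s=w+L$ and with $s'$ the last grid time before $L'-L$. The site $y=\gamma(w+L)$ is then $2$ on $[w+2L,0.9L']$. Since $\|y\|\le v(w+L)+\Delta$, (5.5) shows that

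$$\text{the origin is }2\text{ on }[t_1,0.8L'],\qquad t_1=\Big(1+\frac va\Big)w+4L<0.8L'.\tag{5.7}$$

If $w\le L'/300$, then $t_1\le L'/100$, and (5.6) follows.

It remains to treat $L'/300<w<0.3L'$. Here $w/L$ is large. Lemma 5.6, with $s=0$ and $s'=w-\ell$, shows that the origin is $2$ on $[L/100,(1-4\kappa)w]$. By (5.5),

$$\rho_{t_0}(0)\ge a(1-7\kappa)w,\qquad t_0=(1-6\kappa)w .$$

By (S1), after $t_0$ type $1$ cannot reach the origin before time

$$t_0+\frac{a(1-7\kappa)w-\Delta}b\ \ge\ (1-7\kappa)\Big(1+\frac ab\Big)w-\frac\Delta b .$$

By (5.1), this time exceeds $t_1$ when $L_0$ is large.

So the origin has type $2$ at $t_0$ and at $t_1$, and never has type $1$ in between. A site that leaves type $2$ must pass through type $1$ to return. Hence the origin is $2$ on $[t_0,t_1]$, and (5.6) follows from (5.7).

By the Markov property, the probability of two unclean grid times at least $L$ apart is at most $Cn^Cq_k^2$. Thus

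$$q_{k+1}\le Cn^C\big(q_k^2+e^{-c\sqrt L}\big)+\sup_\eta\mathbb P_\eta\big(\mathcal C(n,n^{1/4})^c\big).$$

We may increase $A$ so that the second form of Lemma 5.4 applies. By Proposition 5.5, the last term is at most $L^{-2A}$ once $L_0$ is large.

For the first scale, use Lemma 5.3 with $\Lambda=B(0,10L_0)$ and $T=L_0$. Its conclusion excludes $G(0,0;L_0)$, provided that all $2$-paths from $(0,0)$ stay in $\Lambda$ up to time $L_0$ and there is a slow arrow in $[L_0/4,L_0]$. Hence

$$q_0\le CL_0^Ce^{-c\sqrt{L_0}}+C(L_0)/\beta_3 .$$

Choose $L_0$ large, then $K_2\ge K_1$ large, and apply Lemma 5.4. $\square$

#### 5.2.4. Proof of Theorem 3.1

Take $K=K_2$ from Proposition 5.7, with $A=4(d+5)/\alpha$, and fix $\beta_3\ge K$. It suffices to consider $x=0$. Let $\mathcal T$ be the set of times at which the origin changes from $2$ to $3$. Then

$$N_t(0)\le3|\mathcal T\cap[0,t]|+2 .$$

For large $n$, choose $k$ with $n^{\alpha/4}\le L=L_k\le n^{3\alpha/8}$, and put $\Delta=\sqrt L$. Outside an event of probability $O(n^{-4})$, uniformly in $\eta$, the following hold.

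* The events $\mathcal S(10n,\Delta)$ and $\mathcal C(10n,\Delta)$ occur.
* All grid times, defined with $10n$ in place of $n$, are clean.
* Each subinterval of $[0,n]$ of length $L/\kappa$ contains at most $n^{\alpha/2}$ arrows pointing to the origin.

We work on this event.

**Claim.** *If $r\ge L/\kappa$ and $I=[t,t+r]\subset[2n/3,n]$, then $\mathcal T\cap I$ is covered by $2\cdot201^d$ subintervals of $I$ of length $20\kappa r$.*

Let $s$ be the last grid time not exceeding $t-r$. For $\sigma\in\mathcal T\cap I$, choose a lineage $\gamma_\sigma$ on $[0,\sigma)$ that ends at the origin. Let $s_\sigma$ be the last grid time with $s_\sigma+L<\sigma$, and put

$$x_\sigma=\gamma_\sigma(s),\qquad y_\sigma=\gamma_\sigma(s_\sigma).$$

By (S2), $\|x_\sigma\|<5r$ and $\|y_\sigma\|\le2L$.

Let $U_\sigma=U(s)$ and $V_\sigma=U(s_\sigma)$ be the times of Lemma 5.6 for this lineage. That lemma gives

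$$|U_\sigma-V_\sigma|\le7\kappa r,\qquad V_\sigma\ge\sigma-L\ge\sigma-\kappa r.\tag{5.8}$$

In particular, $U_\sigma>s+r/2$.

By the usual volume bound, $B(0,5r)$ can be partitioned into at most $201^d$ sets of diameter at most $r/10$. Group the times $\sigma$ according to the set that contains $x_\sigma$. Let $\sigma$ and $\sigma'$ be the first and last times of one group.

Apply (5.5) from $x_{\sigma'}$. It shows that $x_\sigma$ is $2$ on $[s+r/2,U_{\sigma'}-\kappa r]$, so $U_\sigma\ge U_{\sigma'}-\kappa r$. With (5.8), we obtain

$$V_\sigma\ge\sigma'-16\kappa r .$$

Now apply (5.5) from $y_\sigma$. It shows that the origin is $2$ on $[\sigma+3L,\sigma'-17\kappa r]$. The whole group therefore lies in

$$[\sigma,\sigma+3\kappa r]\cup[\sigma'-17\kappa r,\sigma'] .$$

This proves the claim.

Apply the claim repeatedly, starting from $[2n/3,n]$, until the intervals are shorter than $L/\kappa$. If this takes $j$ rounds, then $(20\kappa)^{-j}\le n$. By (5.1), the final number of intervals is at most

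$$(2\cdot201^d)^j\le(20\kappa)^{-j\alpha/2}\le n^{\alpha/2}.$$

Hence $|\mathcal T\cap[2n/3,n]|\le n^\alpha$.

On the exceptional event, bound this number by the Poisson number of $3$-arrows pointing to the origin, and use the Cauchy–Schwarz inequality. We get $\mathbb E_\eta|\mathcal T\cap[2n/3,n]|\le Cn^\alpha$ for all large $n$. Summing over $n=(2/3)^it$ proves the theorem. $\square$

#### 5.2.5. Proof of Corollary 3.2

If $x\sim y$ have different types, one of them preys on the other. Therefore

$$p_*\min_i\beta_i\int_0^t\mathbb P_\eta\big(\eta_s(x)\ne\eta_s(y)\big)\,ds\le\mathbb E_\eta N_t(x)+\mathbb E_\eta N_t(y).$$

This gives the bound for neighbors, and summing along a path gives it for all $x,y$. Under a stationary distribution the integrand is constant in time, so it is zero. $\square$

### 5.3. Model II

The letters $\ell$ and $L$ now refer to (4.1), and the other notation of Section 5.2 is released. Put

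$$\beta=\max_i\beta_i,\qquad c_0=\tfrac12\,5^{-d}\min_i\beta_i,\qquad\theta=\frac{c_0}{8\beta},\qquad c_1=\frac{gc_0}4 .$$

The hypothesis of Theorem 4.1 reads $g\le\theta$.

#### 5.3.1. Densities in cells

The *small cells* are the sets $\ell z+[0,\ell)^d$, and the *large cells* are the sets $Lz+[0,L)^d$, for $z\in\mathbb Z^d$. Two cells of the same size are *adjacent* if they are equal or share a face. The *block* of a small cell $Q_0$ is the cube of $5^d$ small cells centered at $Q_0$.

Let $n_i(Q)$ be the density of type $i$ in the cell $Q$. Let $J_i(Q)$ be the total rate of transitions $i-1\to i$ in $Q$, divided by $|Q|$. For a family $\Lambda$ of cells, put $m_i=\sum_{Q\in\Lambda}n_i(Q)$.

Three inequalities follow from (2.1) and (4.1). First, for adjacent $Q$ and $Q'$,

$$c\,n_{i-1}(Q)\,n_i(Q')\le J_i(Q)\le\beta\, n_{i-1}(Q),\tag{5.9}$$

with $c=c_0$ for small cells and $c=gc_0$ for large cells. Second, if $\Lambda$ is the block of $Q_0$,

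$$J_i(Q_0)\le\beta\, n_{i-1}(Q_0)\,(g+m_i).\tag{5.10}$$

Third, if type $j$ has density at least $1/4$ in a large cell, then each small cell $Q$ inside it satisfies

$$J_j(Q)\ge c_1n_{j-1}(Q).\tag{5.11}$$

Let $\Lambda$ be a finite connected family of cells of one size. A *$\delta$-flow* on $\Lambda$ during $[0,T]$ is a family of nonnegative measurable functions $n_i(Q,t)$, $J_i(Q,t)$ that satisfy $\sum_in_i(Q,t)=1$, (5.9), and

$$\Big|n_i(Q,t)-n_i(Q,0)-\int_0^t\big(J_i(Q,s)-J_{i+1}(Q,s)\big)\,ds\Big|\le\delta .$$

A *flow* is a $0$-flow. In a flow,

$$n_i(Q,t)\ge e^{-\beta(t-s)}n_i(Q,s),\qquad s\le t.\tag{5.12}$$

Any sequence of $\delta$-flows with $\delta\to0$ has a subsequence along which the $n_i$ converge uniformly and the $J_i$ converge weakly. The limit is a flow, and the inequalities (5.10) and (5.11) are preserved. We refer to this as compactness. We write $\lambda(t)=\min_im_i(t)$.

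**Lemma 5.8.** *Given $\Lambda$ and $a>0$, there is $h(a)>0$ such that, in every flow, $\lambda(t)\ge a$ implies $n_i(Q,t+1)\ge h(a)$ for all $i$ and all $Q\in\Lambda$.*

*Proof.* By compactness it suffices to prove positivity. By (5.12), the set of types present in each cell is constant on some open subinterval of $(t,t+1)$. On that interval, (5.9) shows that a cell contains type $i$ whenever it contains $i-1$ and is adjacent to a cell containing $i$.

Suppose that $Q$ contains $i$ but not $i+1$. An adjacent cell cannot contain $i+1$. So it contains $i$ or $i-1$, and in either case it contains $i$. By connectedness no cell contains $i+1$, contrary to $\lambda>0$.

Thus every cell that contains $i$ contains $i+1$, and so every cell contains all three types. $\square$

A $\delta$-flow on a block is *forced* if it satisfies (5.10) and there are types $j,j'$ and a time $\sigma$ such that (5.11) holds in all its cells, with $j$ before $\sigma$ and with $j'$ after $\sigma$.

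**Lemma 5.9.** *There are $a_*\in(0,1/4]$, $T\ge2$ and $\delta>0$, independent of $\ell$ and $L$, with the following property. In every forced $\delta$-flow on the block $\Lambda$ of $Q_0$,*

$$\min_in_i(Q_0,0)\ge a_*\quad\Longrightarrow\quad\min_in_i(Q,T)\ge a_*\ \text{ for all }Q\in\Lambda .$$

*Proof.* By compactness it suffices to treat flows and to obtain $2a_*$ in the conclusion.

(i) *No type stays rare.* We show that there is $\zeta>0$ such that, for each $a>0$, there is $S(a)$ with the following property: if $\lambda(t)\ge a$, then no type $k$ has $m_k\le\zeta$ throughout $[t,t+S(a)]$.

Consider the maximum of $n_{k+1}(Q)n_{k+2}(Q')$ over adjacent cells. By connectedness it is positive on the compact set where $m_k=0$ and

$$\theta/2\le m_{k+1}\le|\Lambda|-\theta/2.\tag{5.13}$$

So it is at least some $c'>0$ when (5.13) holds and $m_k$ is small. By (5.9), if $\zeta\le\theta/2$ is small enough, then $m_k\le\zeta$ and (5.13) imply

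$$m_{k+1}'\le\beta\zeta-c_0c'\le-c_0c'/2 .$$

An interval on which $m_k\le\zeta$ therefore splits into three consecutive parts, possibly empty. On the first, $m_{k+1}\ge|\Lambda|-\theta$. The second has bounded length. On the third, $m_{k+2}\ge|\Lambda|-\theta$.

Whenever $m_{i-1}\ge|\Lambda|-\theta$, inequalities (5.9) and (5.10) give

$$n_i(Q_0)'\ge\big(c_0(1-\theta)-\beta(g+\theta)\big)\,n_i(Q_0)\ge\tfrac12c_0\,n_i(Q_0).$$

Moreover, $h(a)e^{-\beta(s-t)}\le n_i(Q_0,s)\le1$ for $s\ge t+1$. This bounds the length of the first part in terms of $a$, and then the length of the third.

(ii) *All types recover together.* Suppose that $\lambda(t)\ge a$ and that (5.11) holds with a single type $j$ from time $t$ on. Put $k=j-1$. Then

$$m_k'\le\beta m_{k-1}-c_1m_k,\qquad m_{k+1}'\ge c_1m_k-\beta m_{k+1}.$$

Fix $\tau$ with $|\Lambda|e^{-c_1\tau}\le\zeta/2$. By (i), we have $m_k(s)>\zeta$ for some $s\in[t+\tau,\,t+\tau+S(ae^{-\beta\tau})]$.

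The first inequality forces $m_{k-1}\ge c_1\zeta/(2\beta)$ at some time in $[s-\tau,s]$. The second gives $m_{k+1}(s+1)\ge c_1\zeta e^{-\beta}$. By (5.12), $\lambda(s+1)\ge\zeta_1$ for a constant $\zeta_1>0$ that does not depend on $a$.

If the forcing type changes before this argument is complete, restart it at that time, using (5.12). We obtain $S'(a)$ such that, in any forced flow defined up to $t+S'(a)$, $\lambda(t)\ge a$ implies $\lambda\ge\zeta_1$ at some time in $[t+1,t+S'(a)]$.

(iii) *Conclusion.* Put

$$a_1=\zeta_1e^{-\beta S'(\zeta_1)},\qquad a_*=\min\big(h(a_1)/2,\,1/4\big),\qquad T=S'(a_*)+1 .$$

By (ii), there is a last time in $[0,T-1]$ at which $\lambda\ge\zeta_1$, and it lies within $S'(\zeta_1)$ of $T-1$. Hence $\lambda(T-1)\ge a_1$, and Lemma 5.8 completes the proof. $\square$

Fix $a_*$, $T$ and $\delta$ as in Lemma 5.9. A small cell is a *flock* if each type has density at least $a_*$ in it. For a large cell $B$, write $\lambda_B(t)=\min_in_i(B,t)$.

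**Lemma 5.10.** *There is $\zeta_0\in(0,a_*/2]$ such that, for each $a>0$, there are $H(a)\in(0,a]$ and $\delta'>0$ with the following properties. Consider any $\delta'$-flow during $[0,T]$ on adjacent large cells $B,B'$.*

* (a) *If $\lambda_B(T)<\zeta_0$, there are $j,j',\sigma$ such that $n_j(B,t)\ge1/4$ for $t<\sigma$ and $n_{j'}(B,t)\ge1/4$ for $t>\sigma$.*
* (b) *If $\lambda_{B'}(0)\ge a$, then $\lambda_B\ge H(a)$ on $[T-1,T]$.*

*Proof.* Part (b) follows from Lemma 5.8, (5.12) and compactness.

For (a), let $n_k(B,T)<\zeta_0$. If $\zeta_0$ and $\delta'$ are small, then (5.12) and compactness give $n_k(B,t)\le1/(20(1+\beta T))$ on $[0,T]$. By (5.9), $n_{k+1}(B)$ then increases by at most $1/10$ over any subinterval.

Take $j=k+1$ and $j'=k+2$. Let $\sigma$ be the infimum of the times at which $n_{k+1}(B)\le1/2$, or $T$ if there is none. $\square$

#### 5.3.2. Proof of Theorem 4.1

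We construct the process from site clocks. Each site carries an $i$-clock of rate $\beta_i$ for each $i$, with independent uniform marks in $[0,1]$. When the $i$-clock of a site $x$ of type $i-1$ rings, the site takes type $i$ if the mark is at most $f_i(x,\eta)$.

(I) *Regular cells.* Call $[mT,(m+1)T]$ *step $m$*. During this step, the number of transitions $i-1\to i$ in a cell $Q$ has compensator $|Q|\int J_i(Q)$. Continue each of these counting processes after the step by an independent Poisson process.

Theorem 2.4, applied to the cells of one size, gives independent Poisson processes $\Pi_{Q,i,m}$. They are independent of everything defined before step $m$. Call $Q$ *$\delta$-regular* in step $m$ if

$$|\Pi_{Q,i,m}(s)-s|\le\delta|Q|/2\qquad\text{for all }s\le\beta T|Q|\text{ and }i=1,2,3 .$$

For cells of one size these events are independent, and their probability tends to $1$ as $|Q|\to\infty$. On $\delta$-regular cells the densities form a $\delta$-flow.

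Call $(Q,m)$ *open* if all cells in the block of the small cell $Q$ are $\delta$-regular in step $m$. Take $\ell$ so large that this fails with probability at most the constant $\theta_4$ of Theorem 2.3. Also fix a pattern on a small cell in which each type has density at least $1/4$.

(II) *Flocks appear and spread.* Let $a>0$. A small cell is *$a$-seeded* in step $m$ if the following happens at each of its sites during the last unit of time of the step. If the pattern assigns type $i$ to the site, then exactly two rings occur there: first the $(i-1)$-clock, then the $i$-clock, both with marks at most $g5^{-d}H(a)$.

Cells are seeded independently, with a positive probability that does not depend on $L$. If $\lambda_B\ge H(a)$ during that unit of time, every seeded cell in $B$ ends the step in the fixed pattern. It is then a flock.

Say that $Q$ is *reached* in $k$ steps if there are small cells $Q_0,\dots,Q_k=Q$ such that:

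* consecutive cells differ by $\pm\ell e_1$;
* $Q_0$ is $a$-seeded in step $m$;
* $(Q_j,m+1+j)$ is open for each $j<k$.

By Theorem 2.3, there is $k=k(a)$, independent of $L$, for which this has probability at least $9/10$.

Let $E(B,m,a)$ be the event that at least half of the small cells of $B$ are both reached in $k(a)$ steps and more than $k(a)+3$ cells away from the complement of $B$. The events of being reached have a finite range of dependence. By Chebyshev's inequality,

$$\mathbb P(E(B,m,a))\to1\qquad\text{as }L\to\infty .$$

Let $B'$ be adjacent to $B$. Suppose that both are $\delta'$-regular in steps $m,\dots,m+k(a)$, and that $E(B,m,a)$ occurs. We claim that

$$\lambda_{B'}(mT)\ge a\ \Longrightarrow\ \lambda_B(m'T)\ge\zeta_0\ \text{ for some }m<m'\le m+k(a)+1.\tag{5.14}$$

By Lemma 5.10(b), the seeded cells of $B$ are flocks at time $(m+1)T$. Suppose that the conclusion of (5.14) fails. By Lemma 5.10(a), the regular blocks in $B$ carry forced $\delta$-flows in each of the next $k(a)$ steps. By Lemma 5.9, flocks then propagate along open paths.

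So half of the small cells of $B$ are flocks at time $(m+k(a)+1)T$. At that time $\lambda_B\ge a_*/2\ge\zeta_0$, a contradiction.

(III) *Percolation of large cells.* Let $k_1=k(\zeta_0)+1$, let $\zeta_*$ be the $k_1$-fold iterate of $H$ at $\zeta_0$, and let $N=k(\zeta_*)+1$. Fix $\delta'$ so that Lemma 5.10 holds for $\zeta_0$ and for its first $k_1$ iterates.

Call $B$ *alive* when $\lambda_B\ge\zeta_*$, and let $B_z=Lze_1+[0,L)^d$. Declare $(z,n)$ open if the following hold in the period $[nNT,(n+1)NT]$.

* The cells $B_{z-1},B_z,B_{z+1}$ are $\delta'$-regular in every step.
* For $a\in\{\zeta_0,\zeta_*\}$, the events $E(B_{z\pm1},m,a)$ occur whenever steps $m,\dots,m+k(a)$ lie in the period.

Suppose that $B_z$ is alive at the start of the period and that $(z,n)$ is open. Let $B=B_{z\pm1}$. By (5.14) with $a=\zeta_*$, we have $\lambda_B\ge\zeta_0$ at some multiple of $T$ in the period.

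By (5.14) with $a=\zeta_0$ and $B'=B$, the last such time is fewer than $k_1$ steps from the end. By Lemma 5.10(b), $B$ is alive at the end of the period.

A site $(z,n)$ can be closed for one of $R$ reasons, one for each regularity event and each event $E$ listed above. Here $R$ does not depend on $L$, and each reason has probability at most some $\epsilon_L\to0$.

For a fixed reason, the events at sites with mutual distance greater than $2$ are independent. Indeed, $E(B,m,a)$ uses only the clocks of $B$ in step $m$ and the processes $\Pi$ of its small cells in later steps of the period. If $k$ such sites are all closed, at least $k/R$ of them are closed for the same reason. This has probability at most

$$R^k\epsilon_L^{k/R}=\big(R\,\epsilon_L^{1/R}\big)^k .$$

Thus Theorem 2.3 applies when $L$ is large. Start with the fixed pattern in every small cell, so that all large cells are alive. We obtain

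$$\liminf_{n\to\infty}\mathbb P\big(B_0\text{ is alive at time }2nNT\big)\ge19/20 .$$

(IV) *The stationary distribution.* Three given individuals all keep their types for a time $2NT$ with probability at least $e^{-6\beta NT}$. So the probability that $B_0$ contains all three types is bounded below at all large times.

Average the law of the process over $[0,t]$ and over the translations in $[0,\ell)^d$. Any limit point $\nu$ as $t\to\infty$ is stationary [17, Proposition I.1.8] and translation invariant. Under $\nu$, all three types are present with positive probability.

Let $\mathcal A$ be the set of configurations with infinitely many sites of each type. By translation invariance, $\nu(\mathcal A)>0$. A process started in $\mathcal A$ is almost surely in $\mathcal A$ at any fixed time, because no clock has rung at infinitely many sites of each type. Hence $\nu(\,\cdot\mid\mathcal A)$ is stationary and translation invariant. $\square$
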